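# The relative Lehmer problem beyond complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove David's relative Lehmer conjecture, up to ε in the exponent, for every abelian variety with infinitely many supersingular places. This includes all powers of all elliptic curves over ℚ. With a single supersingular place we obtain lower bounds depending only on the degree over the torsion field, and hence the Bogomolov property in every dimension. We also prove the effective Bogomolov conjecture, up to logarithms, for all abelian varieties.

## 1. Introduction

Let $A$ be an abelian variety over a number field $K$, let $\mathcal L$ be an ample symmetric line bundle on $A$, and let $\hat h$ be the Néron–Tate height. For a non-torsion point $P\in A(\bar K)$, let $g(P)$ be the dimension of the smallest algebraic subgroup containing $P$. David's *relative Lehmer conjecture* (see [Ca]) predicts that

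$$\hat h(P)\ \ge\ c(A,\mathcal L)\,[K(A_{\rm tors},P):K(A_{\rm tors})]^{-1/g(P)}.$$

Division points show that the exponent cannot be improved. The conjecture implies the abelian Lehmer conjecture of David and Hindry [DH], which uses $[K(P):K]$ instead. Its case of relative degree 1 is the *Bogomolov property* of $A(K(A_{\rm tors}))$.

### Previous results

- With complex multiplication, the conjecture is known up to ε. This is due to Carrizosa [Ca], following Laurent, David–Hindry, Baker–Silverman and Ratazzi. The analogue for the Weil height $h$ over $K^{\rm ab}$ is due to Amoroso and Zannier [AZ].
- Without complex multiplication, Habegger [Ha] proved the Bogomolov property for $\mathbb Q(E_{\rm tors})$ and $E(\mathbb Q(E_{\rm tors}))$, for elliptic curves $E/\mathbb Q$. After work of Frey, Plessis [Pl] adjoined the maximal totally $v$-adic field. He needs a supersingular place $v$ with conditions on the Galois image, the $j$-invariant and the local degrees. For related results on modular Galois representations, see [AT, CT, Te].
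- In terms of the absolute degree, Masser's general bound has exponent $2\dim A+1+\varepsilon$. Mello [Me] recently obtained the exponent $1+\varepsilon$ for elliptic curves with a supersingular place, and for their products.

To my knowledge, outside the CM case no bound was known for points of arbitrary degree in terms of the relative degree alone. The exponent $1/g(P)+\varepsilon$ was also unknown there for $g(P)\ge2$, even for the absolute degree.

### New results

Call a finite place *supersingular* if $A$ has potentially good, supersingular reduction there. For a proper closed subset $X\subset A_{\bar K}$, let $\omega(X)$ be the least $\delta\geq 1$ such that a nonzero section of $\mathcal L^\delta$ vanishes on $X$. Up to bounded factors, this is the usual obstruction index.

**Theorem A.** *Suppose that $A$ has infinitely many supersingular places, and put $L=K(A_{\rm tors})$. For each $\varepsilon>0$ there is $c>0$ such that every non-torsion $P\in A(\bar K)$ satisfies*

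$$\hat h(P)\ge c\,[L(P):L]^{-1/g(P)-\varepsilon}.$$

*If $g(P)=\dim A$, then moreover $\hat h(P)\ge c\,\omega(X)^{-1-\varepsilon}$, where $X$ is the set of $L$-conjugates of $P$.*

By Elkies [El], the hypothesis holds for all powers of an elliptic curve over a number field with a real embedding.

**Corollary.** *Let $E/K$ be such a curve, for instance any $E/\mathbb Q$, and let $L=K(E_{\rm tors})$. If $P_1,\dots,P_g\in E(\bar K)$ are independent over $\operatorname{End}E_{\bar K}$, then*

$$\hat h(P_1)\cdots\hat h(P_g)\ge c(E,K,g,\varepsilon)\,[L(P_1,\dots,P_g):L]^{-1-\varepsilon}.$$

**Theorem B.** *Let $v\mid p$ be one supersingular place of $A$. Let $M/K$ be an algebraic extension with bounded local degrees above $v$, and put $L=M(A_{\rm tors})$. For each $\varepsilon>0$ there is $c>0$ such that:*

1. *$h(\alpha)\ge c\,[L(\alpha):L]^{-1-\varepsilon}$ for all $\alpha\in\bar K^\times$ that are not roots of unity;*
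2. *$\hat h(P)\ge c\,d^{-1-\varepsilon}d_p^{-2}\ge c\,d^{-3-\varepsilon}$ for all non-torsion $P\in A(\bar K)$, where $d=[L(P):L]$ and $d_p$ is the $p$-part of $d$.*

In particular, $L$ and $A(L)$ have the Bogomolov property. This proves [Pl, Conjecture 1.8] whenever its place $v$ is supersingular. It holds in every dimension, with no condition on the Galois image or on $p$.

The third theorem needs no hypothesis on $A$. An irreducible subvariety $Y$ is *transverse* if it lies in no translate of a proper abelian subvariety. Its *essential minimum* $\mu(Y)$ is the infimum of the $t$ for which the points of height at most $t$ are dense in $Y$.

**Theorem C.** *For every $(A,\mathcal L)$ there are $c,\kappa>0$ such that every transverse $Y\subsetneq A_{\bar K}$ satisfies*

$$\mu(Y)\ge c\,\omega(Y)^{-1}(\log 3\omega(Y))^{-\kappa}.$$

Since $\omega(Y)\ll(\deg Y)^{1/\operatorname{codim}Y}$, this is the effective Bogomolov conjecture up to logarithms. Galateau [Ga] proved a bound of this strength when $A$ has a positive density of ordinary primes. The unconditional bound of David and Philippon [DP] has a larger exponent.

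I do not remove ε or make the constants explicit. The conjectures of David and Plessis remain open for a general abelian variety with no supersingular place.

### Method

A determinant argument shows that points of small height which cluster $p$-adically have a small Hilbert function (§3). We produce clusters from the inseparability of multiplication by a prime (§4), and from Frobenius and wild inertia (§7).

Several ideas come from earlier work:

- The comparison of Hilbert functions and the translation argument in §4 follow Amoroso and Viada [AV].
- Central Galois elements, and strengthening a congruence by multiplying by $p$, appear in [Ha, ADZ, BS].
- Sen's ramification theorem was brought into this subject by Conti and Terracini [CT].
- Growing congruences along the orbit of $[p]$ at one supersingular prime are used in [Me].

## 2. Conventions

We may replace $\mathcal L$ by its cube and $K$ by a finite Galois extension. We may also replace $M$ by its Galois closure, since $K_v$ has finitely many extensions of each degree. These changes replace the relative degree by a divisor of it. So assume that $A$ is semistable, that its endomorphisms are defined over $K$, that $M/K$ is Galois, and that $\mathcal L$ is a cube. Every bundle algebraically equivalent to $\mathcal L$ is then very ample.

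Throughout, $B$ is either a nonzero abelian subvariety of $A$ or $\mathbb G_m$. We write it additively and put $g=\dim B$. A finite place is *good* if $A$ has good reduction there.

If $B$ is abelian, let $\mathcal B$ be its abelian scheme over the good places, embedded in $\mathbb P^n$ by the rigidified extension of $\mathcal L$. If $B=\mathbb G_m$, take $\mathcal B=\mathbb P^1$, $n=1$, $\mathcal L=\mathcal O(1)$ and $\hat h=h$. In both cases $\hat h(NP)\le N^2\hat h(P)$.

Fix $D_0\ge2$ such that, for $D\ge D_0$, forms of degree $D$ define $\mathcal B$ and give all sections of $\mathcal L^D$ on $\mathcal B$. Implied constants depend only on the fixed data and on ε.

Write $H(Y,D)$ for the Hilbert function of a reduced closed subset $Y\subset\mathbb P^n$. We use three standard results. In the first two, $Y$ has pure dimension $r$.

- **(H1)** [Ch] $H(Y,D)\le\binom{D+r}{r}\deg Y$.
- **(H2)** [CP, Corollaire 3] Suppose that $Y$ is a union of components of the zero set of some forms of degree at most $\delta$. Put $m=(n-r)(\delta-1)$. Then $H(Y,D)\ge\binom{D-m+r}{r}\deg Y$ for $D>m$.
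- **(H3)** (Bézout) The components of such a zero set have total degree at most $\delta^n$.

Let $B$ be abelian. A subset is *cut out in degree $\delta$* if it is an intersection of effective divisors algebraically equivalent to $\delta\mathcal L$. This notion is invariant under translations and Galois conjugation.

Adding suitable divisors algebraically equivalent to $\mathcal L$ shows that, for $\delta\geq D_0$, such a set is a zero set of forms of degree $\delta+1$. Also, push-forward by $[N]$ multiplies the algebraic equivalence class of a divisor by $N^{2g-2}$.

Let $V_\delta(X)$ be the common zero set of the forms of degree $\delta$ vanishing on $X\subset B$. It decreases with $\delta$, and it is cut out in degree $\delta$ when $\delta\ge D_0$.

## 3. A determinant inequality

Let $u\mid p$ be a good place, and let $O$ be the valuation ring of $\mathbb C_u$. For rational $t>0$, let $p^t$ denote an element of valuation $t$, where $p$ has valuation 1.

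Given a finite set $Z\subset\mathbb P^n(\mathbb C_u)$, choose primitive coordinates for its points. The forms of degree $D'$ over $O$ then define a submodule of $(O/p^t)^Z$. Let $\operatorname{rk}_t(Z,D)$ be the maximum, over $D'\le D$, of its minimal number of generators. Put $\operatorname{rk}_t(Z)=\sup_D\operatorname{rk}_t(Z,D)$.

Over a valuation ring, a finitely generated submodule of a module with $R$ generators needs at most $R$ generators. We use this repeatedly. In particular, these ranks are subadditive under unions.

**Lemma 3.1.** *For every integer $T\ge1$, we have $\operatorname{rk}_{Tt}(Z,D)\le T^{n+1}\operatorname{rk}_t(Z,D)$.*

*Proof.* Put $R=\operatorname{rk}_t(Z,D)$ and fix a monomial order. Consider the forms of a given degree $D'\le D$ that vanish on $Z$ modulo $p^t$. Their reductions modulo the maximal ideal form a subspace of codimension at most $R$. So, with at most $R$ exceptions, each monomial $x^\alpha$ of degree $D'$ is the leading monomial of the reduction of such a form $F_\alpha$.

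Write the monomials of any fixed degree at most $D$ as $x^{T\alpha+\beta}$, with $0\le\beta_i<T$. The vector $\beta$ determines $|\alpha|$. Hence, with at most $T^{n+1}R$ exceptions, the form $F_\alpha^Tx^\beta$ is defined. These forms vanish on $Z$ modulo $p^{Tt}$, and their reductions have distinct leading monomials. Nakayama's lemma concludes. ∎

We measure sets of $K$-embeddings $\iota:\bar K\to\mathbb C_u$ by the Haar measure of $\operatorname{Gal}(\bar K/K)$.

**Proposition 3.2.** *There is a constant $C_1$, independent of $u$, with the following property. Let $D\ge D_0$ be a square, and let $Z\subset B(\bar K)$ be a finite set of points of height at most $1/D$. Suppose that $\operatorname{rk}_t(\iota Z,D)\le R$ for a proportion at least $\eta>0$ of the embeddings $\iota$. Then*

$$H(Z,D)\le 2\left\lceil\frac{C_1\log D}{\eta t}\right\rceil^{n+1}R .$$

*Proof.* Equip $\mathcal L$ with its canonical metrics [BG, §9.5]. We claim that $H^0(\mathcal L^D)$ is spanned over $\bar K$ by sections whose sup norms are at most 1 above good places, and bounded independently of $D$ above the finitely many other places.

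For $\mathbb G_m$, take the monomials. For abelian $B$, write $D=N^2$ and fix a nonzero section $s$ of $\mathcal L$ on $\mathcal B$. The section $[N]^*s$ of $\mathcal L^D$ has the same sup norms as $s$. The theta group of $\mathcal L^D$ acts irreducibly on $H^0(\mathcal L^D)$ [Mu, §1], and each of its elements is a scalar multiple of an element of finite order. Translations preserve canonical metrics up to a constant, so elements of finite order are isometries. Their images of $[N]^*s$ prove the claim.

Put $H=H(Z,D)\le(D+1)^n$. Choose $H$ of these sections and $H$ points $P_j\in Z$ with nonzero evaluation determinant $\Delta$.

Let $T$ be the integer in the statement, and suppose that $H>2T^{n+1}R$. At each embedding above $u$, the chosen sections are integral forms. At a proportion $\eta$ of these embeddings, Lemma 3.1 and multilinearity of the determinant give $\|\Delta\|\le p^{-tTH/2}$. At archimedean places we use Hadamard's inequality. The product formula gives

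$$-H\le-D\sum_j\hat h(P_j)\le O(H)+\frac H2\log H-\frac{\eta tTH\log p}{2[K:\mathbb Q]}.$$

Thus $\eta tT\ll\log D$, which is false if $C_1$ is large enough. ∎

## 4. Subvarieties with many small points

In this section $B$ is abelian, and $L$ is any field with $K(B_{\rm tors})\subset L\subset\bar K$.

**Proposition 4.1.** *There are $\kappa_0,\delta_0$ with the following property. Let $\delta\ge\delta_0$ and $\theta=\lceil\delta(\log\delta)^{\kappa_0}\rceil$. Let $Y\subset B$ be $L$-irreducible, of dimension $r\ge1$. Suppose that its geometric components have finite stabilizers and are components of a set cut out in degree $\delta$. Then some form of degree $\theta$ vanishes at all points of $Y$ of height at most $1/\theta$, but not on $Y$.*

*Proof.* **Step 1: choice of a prime.** By (H3), $\deg Y\le(\delta+1)^n$. So $Y$, and hence its stabilizer $\bigcap_{y\in Y}(Y-y)$, is cut out in degree $(\delta+1)^n$. This stabilizer is finite, because a subgroup of finite index stabilizes each component. By (H3), its order is $\delta^{O(1)}$.

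For large $\delta$ we can therefore choose a prime $\ell$ not dividing this order, with

$$(\log\delta)^{n+2}\le\ell\le2(\log\delta)^{n+2}.$$

We may assume that $\ell\ge D_0$, and that the places above $\ell$ are good and unramified over $\mathbb Q$.

Suppose that $Y_1+\zeta=Y_2$ for components $Y_1,Y_2$ of $Y$ and $\zeta\in B[\ell]$. Conjugating over $L$ gives $Y+\zeta=Y$, so $\zeta=0$. Hence $[\ell]$ is generically injective on $Y$, and $\deg[\ell]Y=\ell^{2r}\deg Y$.

**Step 2: a lower bound.** Let $V$ be the smallest set cut out in degree $\delta$ that contains $Y$. It is defined over $L$, and the components of $Y$ are components of $V$.

We claim that the components of $[\ell]Y$ are components of $[\ell]V$. Suppose that $[\ell]Y_1\subset[\ell]V_1$, for components $Y_1$ of $Y$ and $V_1$ of $V$. Then $Y_1+\zeta\subset V_1$ for some $\zeta\in B[\ell]$. Conjugating gives $Y\subset V-\zeta$, so $V\subset V-\zeta$ by minimality. As $\zeta$ has finite order, $V=V-\zeta$. Thus $Y_1\subset V_1-\zeta\subset V$, which forces $Y_1=V_1-\zeta$ and proves the claim.

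Given $x\notin[\ell]V$, some form of degree $\delta+1$ vanishes on $V$ and at no preimage of $x$. Pushing its divisor forward shows that $[\ell]V$ is cut out in degree $\ell^{2g-2}(\delta+1)$. So it is a zero set of forms of degree at most $\ell^{2g}\delta$.

Choose a square $D$ between $2n\ell^{2g}\delta$ and $8n\ell^{2g}\delta$. By (H2),

$$H([\ell]Y,D)\gg\ell^{2r}D^r\deg Y.\tag{1}$$

**Step 3: an upper bound modulo $\ell$.** Let $S\subset Y(\bar K)$ be finite, let $u\mid\ell$, and let $\iota$ be any embedding above $u$.

On the geometric special fibre, $[\ell]$ factors through Frobenius. So it is given in $\mathbb P^n$ by $(s_0^\ell:\dots:s_n^\ell)$, where the $s_i$ are sections without common zero of a bundle $\mathcal N$ algebraically equivalent to $\mathcal L^\ell$.

Multiply the $s_i$ by a section of $\mathcal L^{\ell+1}\otimes\mathcal N^{-1}$ that vanishes nowhere on the reduction of $\iota S$. Lift the products to integral forms $F_i$ of degree $\ell+1$ over $K_u^{\rm ur}$. Since $\ell$ is a uniformizer of that field, for $y\in\iota S$ the point $[\ell]y$ has primitive coordinates congruent to $(F_i(y)^\ell)_i$ modulo $\ell$.

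A monomial $x^\alpha$ of degree $D'\le D$ therefore takes the value $F^\alpha(y)^\ell$ at $[\ell]y$, modulo $\ell$. The functions $F^\alpha$ on $\iota S$ lie in a free $O$-module of rank at most $H(Y,(\ell+1)D')$. Raising to the $\ell$-th power is additive modulo $\ell$. So (H1) gives

$$\operatorname{rk}_1(\iota[\ell]S,D)\ll\ell^rD^r\deg Y.\tag{2}$$

**Step 4: comparison.** Choose $\kappa_0$ so that $\theta\ge\ell^2D$, and suppose that the conclusion fails. Then a form of degree $D$ vanishes on $[\ell]Y$ as soon as it vanishes at the images of the points of $Y$ of height at most $1/\theta$. So $H([\ell]S,D)=H([\ell]Y,D)$ for some finite set $S$ of such points.

The points of $[\ell]S$ have height at most $1/D$. Proposition 3.2 with $\eta=t=1$, together with (1) and (2), gives $\ell^r\ll(\log\delta)^{n+1}$. This contradicts the choice of $\ell$ for large $\delta$. ∎

**Corollary 4.2.** *There is $\kappa_1$ with the following property. Let $\delta$ be large and put $\theta(\delta)=\lceil\delta(\log\delta)^{\kappa_1}\rceil$. Let $X\subsetneq B$ be $L$-irreducible with $\omega(X)\le\delta$. Suppose that the points of height at most $1/\theta(\delta)$ are dense in $X$. Then one of the following holds:*

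1. *$X$ is finite and consists of isolated points of $V_{\theta(\delta)}(X)$;*
2. *$\omega(X+B')\le\delta$ for some abelian subvariety $0\ne B'\ne B$.*

*Proof.* Put $\delta_1=\delta$ and $\delta_{i+1}=\lceil\delta_i(\log\delta_i)^{\kappa_0}\rceil$, and choose $\kappa_1$ so that $\delta_g\le\theta(\delta)$. Let $V_i=V_{\delta_i}(X)$. Let $r_i$ be the largest dimension of an $L$-component of $V_i$ containing $X$. Then $r_1\le g-1$.

Assume that (2) fails. For $i<g$, let $Y$ be such a component of $V_i$, of positive dimension. Its geometric components have a common connected stabilizer $B'$, since abelian subvarieties are defined over $K$. As $X+B'\subset Y\subset V_1$, we have $B'=0$. Proposition 4.1 now gives $Y\not\subset V_{i+1}$.

So $r_{i+1}<r_i$ whenever $r_i>0$. Hence $r_g=0$, which gives (1). ∎

The next lemma handles the second alternative uniformly in $B'$.

**Lemma 4.3.** *There is a finite set $\mathcal F$ of abelian subvarieties of $B$ such that the following hold for every abelian subvariety $B'$.*

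*(a) There is $B_0\in\mathcal F$ such that $B_0\to B/B'$ is an isogeny, and $\hat h(Q)\le4\hat h(P)$ whenever $Q\in B_0\cap(P+B')$. Moreover, if $\omega(X+B')\le\delta$, then $B_0\cap(X+B')$ has obstruction index at most $\delta+1$ in $B_0$.*

*(b) Some homomorphism $B\to B_1$ from a fixed finite list, with $B_1\in\mathcal F$, restricts to an isogeny $B'\to B_1$.*

*Proof.* Give $B(\bar K)\otimes\mathbb R$ the norm $\hat h^{1/2}$. By Poincaré reducibility, the orthogonal projector $e'$ onto $B'$ belongs to $\operatorname{End}(B)\otimes\mathbb Q$. These projectors form a bounded subset of a finite-dimensional space of operators.

So there is a finite list of subvarieties $B_1$, with projectors $e_1$, such that every $B'$ has $\|e'-e_1\|\le1/2$ for some $B_1$ of the same dimension. Let $\mathcal F$ consist of these $B_1$ and their orthogonal complements $B_0$.

For $Q\in B'$ we have $\|e_1Q\|\ge\|Q\|/2$, so a fixed integral multiple of $e_1$ gives (b).

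For $Q\in B_0$ we have $\|(1-e')Q\|\ge\|Q\|/2$. Hence $B_0\cap B'$ is finite. If also $Q\in P+B'$, then $(1-e')Q=(1-e')P$, so $\|Q\|\le2\|P\|$.

Finally, let $s\neq0$ be a section of $\mathcal L^\delta$ vanishing on $X+B'$. Since $B_0+B'=B$, some translate of $s$ by a point of $B'$ is nonzero on $B_0$. This translate still vanishes on $X+B'$, which gives the last assertion of (a). ∎

**Proof of Theorem C.** We use induction on $\dim A$, with $B=A$ and $L=\bar K$. Let $\delta$ be the maximum of $\omega(Y)$ and a large constant. If $\mu(Y)\ge1/\theta(\delta)$, we are done.

Otherwise alternative (2) of Corollary 4.2 holds, since $\dim Y\ge1$. Take $B_0$ from Lemma 4.3(a), and let $Y_0$ be a component of $B_0\cap(Y+B')$. It maps onto the image of $Y$ under the isogeny $B_0\to A/B'$. So $Y_0$ is a proper transverse subvariety of $B_0$, with $\omega(Y_0)\le\delta+1$ and $\mu(Y_0)\le4\mu(Y)$.

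Since $0<\dim B_0<\dim A$ and $B_0$ lies in a finite set, the induction hypothesis concludes. ∎

## 5. Multiplication by $p$

Fix a good place $v\mid p$, and let $O$ be the valuation ring of $\mathbb C_v$. For a finite set $Z\subset\mathcal B(O)$, let $\mathcal R(Z)\subset O^Z$ be the ring of restrictions of functions regular near the reduction of $Z$.

Choose a linear form $x_0$ that is a unit on $Z$. The functions $x_i/x_0$ generate a finite $O$-algebra in $O^Z$. This algebra contains the inverse of each of its unit-valued elements, so it equals $\mathcal R(Z)$.

Thus $\operatorname{rk}_t(Z)$ is the number of generators of the image of $\mathcal R(Z)$ in $(O/p^t)^Z$. In particular, **for abelian $B$ it is invariant under translation**.

**Lemma 5.1.**

*(a) $\operatorname{rk}_{\min(pt,1)}([p]Z)\le\operatorname{rk}_t(Z)$.*

*(b) If $x\equiv y\bmod p^t$, then $[p]x\equiv[p]y\bmod p^{\min(pt,\,t+1)}$.*

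*Proof.* Over $O/p$, the map $[p]$ factors through relative Frobenius. So a function $f$ regular near the reduction of $[p]Z$ satisfies

$$f\circ[p]=\sum c_if_i^p+pf_0,$$

with $c_i\in O$ and with all $f_i$ regular near the reduction of $Z$. This gives (b).

If functions $b_j$ generate $\mathcal R(Z)$ modulo $p^t$, then every $f\circ[p]$ is a combination of the $b_j^p$ modulo $p^{\min(pt,1)}$. This gives (a). ∎

The next lemma places no restriction on the ramification of the points.

**Lemma 5.2.** *Let $F\supset K_v$ be an extension of $\mathbb Q_p^{\rm ur}$ of finite degree $e_0$. Let $Z\subset B(\bar K_v)$ be finite and stable under $\operatorname{Gal}(\bar K_v/F)$, with reduction $\bar Z$. If $s\geq1$ is an integer with $p^s\ge e_0$, then*

$$\operatorname{rk}_s([p^{3s}]Z)\le|\bar Z|+2s^{n+1}p^{-s}|Z|.$$

*Proof.* Put $t=p^{-2s}$. Let $\Omega\subset Z$ be a Galois orbit, of size $e$. A point of $\Omega$ generates over $F$ a field of degree $ee_0$ over $\mathbb Q_p^{\rm ur}$. Its ring of integers is $\mathbb Z_p^{\rm ur}[\varpi]$, where $\varpi$ has valuation $1/(ee_0)$.

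Suppose first that $ee_0\le p^{2s}$. Then the integral affine coordinates of these points are congruent to Teichmüller representatives modulo $p^t$. So any two points from such orbits that have the same reduction are congruent modulo $p^t$. By Lemma 5.1(b), their images under $[p^{3s}]$ are congruent modulo $p^s$. All these orbits together contribute at most $|\bar Z|$.

Now suppose that $ee_0>p^{2s}$. Modulo $p^t$, the values of any monomial on $\Omega$ are a combination of the functions $\sigma\mapsto\sigma(\varpi)^i$ with $i<tee_0$. Hence

$$\operatorname{rk}_t(\Omega)\le\lceil tee_0\rceil\le2p^{-s}e.$$

Lemma 5.1(a) gives $\operatorname{rk}_1([p^{3s}]\Omega)\le2p^{-s}e$. Apply Lemma 3.1 with $T=s$ and sum over the orbits. ∎

## 6. The Galois group at a supersingular place

In §§6–7, the place $v\mid p$ is supersingular, $L=M(A_{\rm tors})$ is as in Theorem B, and $G=\operatorname{Gal}(L/K)$. All torsion points of $B$ are $L$-rational; for $\mathbb G_m$ this follows from the Weil pairing. Put $W=B[p^\infty]$.

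An *orbit* means a $\operatorname{Gal}(\bar K/L)$-orbit in $B(\bar K)$. The group $G$ acts on the set of orbits. For a $K$-embedding $\iota:\bar K\to\mathbb C_v$, let $I_\iota\subset G$ be the inertia group.

We use two theorems of Sen.

- **(S1)** [S73] The image of inertia in a Hodge–Tate representation is open in the $\mathbb Q_p$-points of its Zariski closure.
- **(S2)** [S72] Let $I$ be the group of an infinite totally ramified $p$-adic Lie extension of a $p$-adic field with absolute ramification index $e$. Let $(I_m)$ be a Lie filtration, and let $(I^x)$ be the upper ramification filtration. Then $I^{em+c}\subset I_m\subset I^{em-c}$ for some $c$ and all $m$.

**Lemma 6.1.** *In $GL(V_pA)$, the image of inertia at $v$ is open in the image of the decomposition group, and it contains an open group of scalars.*

*Proof.* After a finite extension of $K_v$, the residue field has $p^f=a^2$ elements and the Frobenius endomorphism of the reduction is $[a]$, with $a$ a power of $p$. The representation $V_pA$ is crystalline, and $\varphi^f$ acts on $D_{\rm cris}(V_pA)$ as $a^{-1}$ [Fo].

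Let $\mathbf G\supset\mathbf I$ be the Zariski closures of the images of the local Galois group and of inertia. On representations of $\mathbf G$, the fibre functor $D_{\rm cris}$ becomes isomorphic to the forgetful functor over $\bar{\mathbb Q}_p$. Its tensor automorphism $\varphi^f$ thus defines an element of $\mathbf G(\bar{\mathbb Q}_p)$, namely the scalar $a^{-1}$. Hence $\mathbf G$ contains the scalars. Moreover, for every representation of $\mathbf G$, the operator $\varphi^f$ is semisimple and its eigenvalues are integral powers of $a$.

A faithful representation of $\mathbf G/\mathbf I$ is unramified, so $\varphi^f$ is conjugate on it to geometric Frobenius. By compactness its eigenvalues are units. They are therefore all 1, and Frobenius acts trivially. So $\mathbf G=\mathbf I$, and (S1) concludes. ∎

**Proposition 6.2.** *There are a central element $\phi\in G$, a power $a>1$ of $p$, closed normal pro-$p$ subgroups $U_0\supset U_1\supset\cdots$ of $G$, an integer $C\geq1$ and a number $\eta>0$ with the following properties.*

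*(a) For every orbit $X$ and every $\iota$, the sets $\iota\phi X$ and $\iota[a]X$ have the same reduction.*

*(b) We have $\bigcap U_m=1$, $[U_m:U_{m+1}]\le p^C$ and $[U_i,U_j]\subset U_{i+j+1}$. The group $U_{m+j}$ is the set of $p^j$-th powers of elements of $U_m$.*

*(c) $U_m$ acts trivially on $W[p^m]$. It contains a central element $z_m$ acting on $W$ as a scalar $a_m$, where $a_m-1$ divides $p^{m+C}$ in $\mathbb Z_p$.*

*(d) $U_0\cap I_\iota$ has finite index in $I_\iota$.*

*(e) Let $1\le k\le m$, and let $\Lambda$ be a subgroup of $G$ containing $U_m$ but not $U_{m-1}$. For a proportion at least $\eta$ of the embeddings $\iota$, there is $\tau\in I_\iota\cap U_{m-k}$ with $\tau^{p^{k-1}}\notin\Lambda$.*

*(f) Let $1\le k\le m$ and $\tau\in I_\iota\cap U_{m-k}$. Then $\iota(\tau y/y)\equiv1\bmod p^{\lambda}$ for all nonzero $y\in L^{U_m}$, where $\lambda=p^{-Ck}$.*

*Proof.* Fix an embedding $\iota_0$ and put $I=I_{\iota_0}$.

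By Lemma 6.1, some lift of a positive power of Frobenius acts trivially on $T_pA$. A further power acts trivially on $M$, and as a power of $p$ on the prime-to-$p$ torsion of $A$. Its image $\phi\in G$ is central. So for every $\iota$, some lift of $\phi$ induces that same power of Frobenius on the residue field. This power of Frobenius acts on the special fibre of $\mathcal B$ as $[a]$, for some power $a$ of $p$. This proves (a).

Let $G'\subset G$ be the normal subgroup acting trivially on $M$ and on the prime-to-$p$ torsion of $A$. It embeds in $GL(T_pA)$. The group $I\cap G'$ is open in $I$, by good reduction and the hypothesis on $M$.

Let $\mathfrak i$ be a lattice in the Lie algebra of $I\cap G'$, and let $\mathfrak u$ be the sum of its $G$-conjugates. Then $\mathfrak u$ is a lattice in an ideal of $\operatorname{Lie}G'$. After scaling $\mathfrak i$ by a power of $p$, we have

$$\exp\mathfrak i\subset I\cap G',\qquad \exp\mathfrak u\subset G',\qquad\mathfrak u\subset p^2\operatorname{End}(T_pA),\qquad[\mathfrak u,\mathfrak u]\subset p^2\mathfrak u .$$

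Set $U_m=\exp(p^m\mathfrak u)$. These are uniform pro-$p$ groups, and (b) is standard [DDMS, Chapters 4 and 9]. Property (d) is clear.

By Lemma 6.1, $\mathfrak i$ contains a nonzero scalar $\xi_0$. Taking $z_m=\exp(p^m\xi_0)$ gives (c); for $\mathbb G_m$ we use the Weil pairing.

For (e), the map $\xi\mapsto\exp(p^{m-1}\xi)$ identifies $\mathfrak u/p\mathfrak u$ with $U_{m-1}/U_m$, and $\Lambda$ determines a proper subspace. Some conjugate $\sigma\mathfrak i\sigma^{-1}$ contains an element $\xi$ whose class lies outside this subspace. This condition depends only on the image of $\sigma$ in the finite group $GL(\mathfrak u/p\mathfrak u)$. So it holds for a proportion of $\sigma$ bounded below by a constant. Take $\iota=\iota_0\sigma^{-1}$ and $\tau=\exp(p^{m-k}\xi)$.

For (f), we may assume that $\iota=\iota_0$. The groups $I_m=I\cap U_m$ agree with a Lie filtration up to a bounded shift of indices. By (S2), after scaling $\mathfrak i$ once more at the outset, we have $I^{em+c}\subset I_m\subset I^{em+1}$ for all $m\geq 0$.

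The group $Q=I/I_m$ is the Galois group of $\iota(L^{U_m})K_v^{\rm ur}$ over $K_v^{\rm ur}$. Put $x=e(m-k)+1$. Then $\tau$ maps into $Q^x$, and $|Q^{x-1}|\le p^{O(k)}$. In the lower numbering, $\tau$ therefore lies in $Q_i$ for an integer

$$i\ge\int_0^x[Q:Q^y]\,dy\ge[Q:Q^{x-1}]\ge|Q|\,p^{-O(k)}.$$

Thus $\tau y/y\equiv1\bmod\varpi^i$ for all nonzero $y$ in that field, where the uniformizer $\varpi$ has valuation $1/(e|Q|)$. Enlarging $C$ gives (f). ∎

## 7. The arithmetic step

A *transform* of an orbit $X$, with *multiplier* $N\ge1$, is an orbit $[N]\sigma X+\zeta$ with $\sigma\in G$ and $\zeta\in W$.

Let $\Sigma(X)$ be the stabilizer of $X$ in $W$. Since $W$ is $L$-rational, two points of $X$ that differ by an element of $W$ differ by an element of $\Sigma(X)$.

If $B$ is abelian, let $\nu(X)$ be the $p$-part of $|X|$. If $B=\mathbb G_m$, let $\nu(X)=|\Sigma(X)|$.

**Proposition 7.1.** *Let $\varepsilon>0$, and let $\delta$ be large in terms of $\varepsilon$. Let $X$ be the orbit of a non-torsion point, and put $\nu=\nu(X)$. There is a union $Z$ of at most $\delta^\varepsilon$ transforms of $[\nu]X$, with multipliers at most $\delta^\varepsilon$, having the following property. If $D\in[\delta,\delta^2]$ is a square and $\hat h\le1/D$ on $Z$, then $H(Z,D)<|Z|$.*

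*Proof.* **Normalization.** Multiplication by $|\Sigma(X)|$ divides the size of $X$ by $|\Sigma(X)|$ and makes its stabilizer in $W$ trivial. So we may assume that $\Sigma(X)=0$. Then multiplication by any power of $p$ is injective on $X$. Put $d=|X|$.

Let $\Lambda$ be the open subgroup of those $\gamma\in U_0$ for which

$$\gamma X=X+c(\gamma)\quad\text{for some }c(\gamma)\in W.$$

The element $c(\gamma)$ is unique, and $c:\Lambda\to W$ is a continuous cocycle. For $\sigma,\sigma'\in U_0$ and $N$ a power of $p$, we have

$$[N]\sigma X\text{ meets }[N]\sigma'X+W\quad\Longrightarrow\quad\sigma\Lambda=\sigma'\Lambda.\tag{3}$$

Let $m$ be the least integer with $U_m\subset\Lambda$. Since $W$ is divisible, we can translate $X$ by an element of $W$ so that $c(z_m)=0$. Comparing $c(\gamma z_m)$ with $c(z_m\gamma)$ then gives $(a_m-1)c(\gamma)=0$.

Now replace $X$ by $[p^C]X$. This does not change $\Lambda$ or $d$, and it costs only a constant factor in the multipliers. We obtain

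$$c(\Lambda)\subset W[p^m].$$

Let $k$ be the least integer with $p^k\ge(\log\delta)^{n+2}$.

**Case 1: $m<k$.** We use Frobenius. The orbit $[p^m]X$ is fixed by $\Lambda$. Put

$$X^*=\bigcup_{\sigma\in U_0/\Lambda}\sigma[p^m]X,\qquad Z_0=\bigcup_{0\le j<J}[a^j]\phi^{-j}X^*,\qquad Z=[p^{3s}]Z_0,$$

where $s=\lfloor\varepsilon\log\delta/(4\log p)\rfloor$ and $J$ is a constant chosen below.

By (3), multiplication by powers of $p$ is injective on $X^*$. Different values of $j$ give points of different heights. Hence $|Z|=|Z_0|=J|X^*|$.

By Proposition 6.2(a), the reduction of $\iota Z_0$ has at most $|X^*|$ points. The set $Z_0$ is defined over $L^{U_0}$, which is finitely ramified at $v$ by Proposition 6.2(d). For large $\delta$, Lemma 5.2 therefore gives

$$\operatorname{rk}_s(\iota Z)\le\bigl(1/J+2s^{n+1}p^{-s}\bigr)|Z|\le2|Z|/J\qquad\text{for all }\iota .$$

For $D\le\delta^2$, the integer $\lceil C_1\log D/s\rceil$ is at most an integer $T_0$ independent of $\delta$ and $J$. Take $J=5T_0^{n+1}$. Proposition 3.2, with $t=s$ and $\eta=1$, gives $H(Z,D)\le\frac45|Z|$.

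The number of transforms is $(\log\delta)^{O(1)}$, and the multipliers are at most $\delta^{3\varepsilon/4}(\log\delta)^{O(1)}$. Both are at most $\delta^\varepsilon$ for large $\delta$.

**Case 2: $m\ge k$.** We use wild inertia, after removing the cocycle by a translation.

On $U_m$, the cocycle $p^kc$ is a homomorphism to $W[p^{m-k}]$. So it kills $U_{2m-k}$, and its values are fixed by $U_{m-k}$. Therefore

$$p^k\sigma\bigl(c(\sigma^{-1}\gamma\sigma)\bigr)=p^kc(\gamma)\qquad(\sigma\in U_{m-k},\ \gamma\in U_m).\tag{4}$$

There is $S_1\in B(L)$ with $\gamma S_1-S_1=\nu c(\gamma)$ for all $\gamma\in U_m$. For $\mathbb G_m$ this is Hilbert's Theorem 90. For abelian $B$, take $S_1=b\sum_{x\in X}x$, where $bd\equiv\nu\bmod p^m$.

Let $\mathcal T$ be a set of representatives of $U_{m-k}/U_m$, and put

$$S=p^k\sum_{\sigma\in\mathcal T}\sigma S_1,\qquad N=p^k|\mathcal T|\,\nu .$$

By (4), $\gamma S-S=Nc(\gamma)$ for $\gamma\in U_m$. Also $\sigma S-S\in W$ for $\sigma\in U_{m-k}$, because $\sigma$ permutes the summands modulo $W$.

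Thus the orbit $X_0=[N]X-S$ is fixed by $U_m$. For $\sigma\in U_{m-k}$, the set

$$X_\sigma=\sigma X_0+S=[N]\sigma X+(S-\sigma S)$$

is a transform of $[\nu]X$. In particular, the height of $S$ plays no role.

Put $s=Ck$ and $Z=\bigcup_{\sigma\in\mathcal T}[p^s]X_\sigma$. The number of transforms and their multipliers are $(\log\delta)^{O(1)}$.

Take $\iota$ and $\tau$ as in Proposition 6.2(e), and put $Z_\sigma=\bigcup_{0\le i<p^k}X_{\tau^i\sigma}$. We claim that

$$\operatorname{rk}_\lambda(\iota Z_\sigma)\le d,\qquad\text{where }\lambda=p^{-Ck}.\tag{5}$$

Since $U_m$ is normal, $\sigma X_0$ is defined over $L^{U_m}$.

*Proof of (5) for abelian $B$.* In any degree, consider the $\iota$-integral forms over $L^{U_m}$. Those vanishing on $\sigma X_0$ form a direct summand of corank at most $d$. By Proposition 6.2(f), each of them is congruent modulo $p^\lambda$ to its conjugates under the $\tau^i$. So each vanishes modulo $p^\lambda$ on $\iota(Z_\sigma-S)$. Translation invariance of the rank gives (5).

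*Proof of (5) for $\mathbb G_m$.* We use multiplicative notation. Let $\sum f_jx^j$ be the monic polynomial with root set $\sigma X_0$. Then $X_{\tau^i\sigma}$ is the root set of $\sum\tau^i(f_j)S^{-j}x^j$. By Proposition 6.2(f), after a common scaling these polynomials are primitive at $\iota$ and congruent modulo $p^\lambda$. So one primitive binary form of degree $d$ vanishes on $\iota Z_\sigma$ modulo $p^\lambda$. This gives (5).

By (5) and Lemma 5.1(a), we have $\operatorname{rk}_1(\iota[p^s]Z_\sigma)\le d$.

Next we count points. Suppose that $\sigma^{-1}\tau^i\sigma\in\Lambda$ with $0<i<p^k$. Then $\sigma^{-1}\tau^{p^{k-1}}\sigma\in\Lambda$. But this element is congruent to $\tau^{p^{k-1}}$ modulo $U_m$, which contradicts the choice of $\tau$. Hence (3) gives $|[p^s]Z_\sigma|=p^kd$.

The sets $[p^s]Z_\sigma$ are pairwise equal or disjoint. Indeed, their translates by $-p^sS$ are orbits under the preimage of $\langle\tau\rangle U_m$ in $\operatorname{Gal}(\bar K/K)$.

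It follows that $\operatorname{rk}_1(\iota Z)\le p^{-k}|Z|$ for a proportion at least $\eta$ of the embeddings. Proposition 3.2 gives

$$H(Z,D)\ll(\log\delta)^{n+1}p^{-k}|Z|\le|Z|/\log\delta .$$

So $H(Z,D)<|Z|$ for large $\delta$. ∎

## 8. Proofs of Theorems A and B

**Proof of Theorem B.** Let $B=A$ or $\mathbb G_m$, and let $\varepsilon\le1/2$. Let $X$ be the orbit of a non-torsion point $P$, with $d=|X|$. Let $\delta$ be the maximum of $|[\nu]X|$ and a large constant, and take $Z$ from Proposition 7.1.

Then $|Z|\le\delta^{1+\varepsilon}$. Choose a square $D$ between $\delta^{1+\varepsilon}$ and $4\delta^{1+\varepsilon}$. Since $D\ge|Z|$, we have $H(Z,D)=|Z|$. So some point of $Z$ has height greater than $1/D$. Hence

$$\hat h(\nu P)\gg|[\nu]X|^{-1-3\varepsilon}.$$

For $B=A$ we have $\nu=d_p$, which gives (2). For $\mathbb G_m$ we have $\hat h(\nu P)=\nu\hat h(P)$ and $|[\nu]X|=d/\nu$, which gives (1). ∎

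For Theorem A we need to interpolate in a much smaller degree.

**Lemma 8.1.** *Let $X_1,\dots,X_J$ be distinct orbits. Suppose that each $X_i$ consists of isolated points of $V_\theta(X_i)$. Then $H(\bigcup X_i,D)=\sum|X_i|$ for $D\ge Jn\theta$.*

*Proof.* Write $i\preceq j$ if $X_i\subset V_{n\theta}(X_j)$. This relation is reflexive and transitive.

Suppose that $i\preceq j\preceq i$ with $i\neq j$. Then $X_i\cup X_j$ consists of isolated points of $V_\theta(X_i)\cap V_\theta(X_j)$. By (H2), some form of degree $n\theta$ vanishes on $X_j$ but not on $X_i$, a contradiction. So $\preceq$ is a partial order. Renumber the orbits so that $i\preceq j$ implies $i\le j$.

For $j>i$, the orbit $X_j$ is not contained in $V_{n\theta}(X_i)$. As that set is defined over $L$, they are disjoint. So there is a form $F_i$ of degree $n\theta$ that vanishes on $X_i$ and at no point of any later orbit.

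By (H2), the degree $D$ multiples of $F_1\cdots F_{j-1}$ take arbitrary values on $X_j$. They vanish on all earlier orbits, and the lemma follows. ∎

**Proof of Theorem A.** Take $M=K$. Call a point of $B$ *generic* if it lies in no proper algebraic subgroup of $B$. We prove the following for all nonzero abelian subvarieties $B\subset A$, by induction on $g=\dim B$.

> (∗) Let $0<\varepsilon\le1$, and let $\delta$ be large in terms of $\varepsilon$. If $P\in B(\bar K)$ is generic and its orbit $X$ has $\omega(X)\le\delta$, then $\hat h(P)>\delta^{-1-\varepsilon}$.

**Step 1.** *For any fixed $\varepsilon$ and large $\delta$, the orbit $X$ of a counterexample to (∗) consists of isolated points of $V_{\theta(\delta)}(X)$.*

Otherwise Corollary 4.2 gives $0\ne B'\ne B$ with $\omega(X+B')\le\delta$. Take $B_0$ from Lemma 4.3(a), and choose $Q\in B_0\cap(P+B')$.

The point $Q$ is generic in $B_0$, and $\hat h(Q)\le4\delta^{-1-\varepsilon}$. Its orbit lies in $B_0\cap(X+B')$, so it has obstruction index at most $\delta+1$. This contradicts (∗) for $B_0$ and $\varepsilon/2$, since there are only finitely many possible $B_0$. If $B$ is simple, no such $B'$ exists, so this step also covers the start of the induction.

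**Step 2.** Let $P$ be a counterexample, and put $\varepsilon_1=\varepsilon/(40g)$. By Step 1 and (H3), $d=|X|\le\delta^{2n}$.

Fix in advance $\lceil2n/\varepsilon_1\rceil$ supersingular places with distinct residue characteristics. The product of the corresponding $d_p$ divides $d$. So one of these places has $d_p\le\delta^{\varepsilon_1}$.

Apply Proposition 7.1 at this place, with $\varepsilon_1$. We obtain a union $Z$ of $J\le\delta^{\varepsilon_1}$ distinct transforms $X_i$ of $X$, with multipliers $N_i\le\delta^{2\varepsilon_1}$. Their points are generic, and

$$\omega(X_i)\le N_i^{2g-2}\delta+1\le\delta_1:=\lceil\delta^{1+\varepsilon/10}\rceil,\qquad \hat h|_{X_i}\le\delta^{-1-9\varepsilon/10}\le\delta_1^{-1-\varepsilon/2}.$$

By Step 1, applied with $\delta_1$ and $\varepsilon/2$, each $X_i$ consists of isolated points of $V_{\theta(\delta_1)}(X_i)$.

Choose a square $D$ between $\delta^{1+\varepsilon/2}$ and $4\delta^{1+\varepsilon/2}$. For large $\delta$ we have $D\ge Jn\theta(\delta_1)$, so Lemma 8.1 gives $H(Z,D)=|Z|$. But $\hat h\le1/D$ on $Z$, so Proposition 7.1 gives $H(Z,D)<|Z|$. This contradiction proves (∗).

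**Step 3.** The case $B=A$ of (∗) is the second assertion of the theorem.

For the first, let $B'$ be the identity component of the smallest algebraic subgroup containing $P$. Lemma 4.3(b) maps $P$ to a generic point $Q$ of one of finitely many subvarieties $B_1$, of dimension $g(P)$. We have $\hat h(Q)\ll\hat h(P)$, and the orbit of $Q$ has at most $[L(P):L]$ points.

Counting dimensions of spaces of sections, this orbit has obstruction index at most $[L(P):L]^{1/g(P)}+1$. Now apply (∗) to $B_1$. ∎

**Proof of the Corollary.** Put $h_i=\hat h(P_i)$ and $d=[L(P_1,\dots,P_g):L]$. We may assume that $h_1$ is the smallest $h_i$ and that $\prod h_i\le1$.

Let $N_i=\lceil(h_i/h_1)^{1/2}\rceil$, choose $Q_i$ with $N_iQ_i=P_i$, and put $\Pi=\prod N_i^2$. The point $(Q_i)\in E^g$ is generic, has height at most $gh_1$, and has degree at most $d\Pi$ over $L$. Theorem A gives $h_1^g\gg(d\Pi)^{-1-\varepsilon}$. Therefore

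$$\prod h_i\gg h_1^g\,\Pi\gg d^{-1}(d\Pi)^{-\varepsilon}.$$

Theorem A for $E$ gives $h_1\gg d^{-2}$, so $\Pi\ll d^{2g}$. Rescaling ε finishes the proof. ∎
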